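\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\lap}{\triangle}
\newcommand{\ev}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{The stress tensor of the massless Sine--Gordon model\\
for all $\beta^2<8\pi$ and without cutoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

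\begin{document}
\maketitle

\begin{abstract}
We construct the operator $\partial_\mu\phi\,\partial_\nu\phi$ and the stress tensor of the massless Sine--Gordon model in the whole subcritical range $\beta^2<8\pi$. With an adiabatic cutoff and finitely many local counterterms, the numerator and the denominator of the Euclidean Gell-Mann--Low formula converge to entire functions of the coupling, for any number of insertions at distinct points. The stress tensor whose potential term carries the factor $1-\beta^2/8\pi$ obeys the Ward identities for translations. We then remove the adiabatic cutoff, for every positive coupling, and obtain Wightman fields on Minkowski space-time with a conserved stress tensor. Uniqueness of the vacuum is left open. The earlier construction of these operators by Fr\"ob and Cadamuro requires $\beta^2<4\pi$ and an adiabatic cutoff.
\end{abstract}

\section{Introduction}

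The massless Sine--Gordon model is the two-dimensional scalar theory with Euclidean action
\begin{equation}
S[\phi]=\int\Big[\tfrac12\partial^\mu\phi\,\partial_\mu\phi-gV\Big]\dd^2x,\qquad V=\e^{\ii\beta\phi}+\e^{-\ii\beta\phi}.
\end{equation}
One starts with a Schwartz function $g$, the adiabatic cutoff, and would like to end with a constant. The ultraviolet behaviour is governed by the scaling dimensions of $V$ and of $g$,
\begin{equation}
a=\frac{\beta^2}{4\pi},\qquad\theta=2-a .
\end{equation}
Normal ordering renormalises the interaction for $\beta^2<4\pi$. A new divergence appears at each of the values $\beta^2=8\pi(1-1/n)$ with $n$ even, and these accumulate at $8\pi$.

For $\beta^2<4\pi$ the model was constructed by Fr\"ohlich~\cite{F76}, and the massless theory in infinite volume was obtained by Fr\"ohlich and Park~\cite{FP77,FP78} from correlation inequalities. Ultraviolet stability beyond $4\pi$ goes back to Benfatto, Gallavotti, Nicol\`o, Renn and Steinmann~\cite{BGN,NRS}. Renormalisation group constructions are due to Brydges and Kennedy~\cite{BK87} and Dimock and Hurd~\cite{DH}. In finite volume and for real coupling the whole range $\beta^2<8\pi$ is now covered: Pelai\v{c}~\cite{Pel} treats the massive model on a torus, and Bonnefont, Rajam\"aki and Vargas~\cite{BRV} construct the measure for a large class of covariances, leaving correlation functions to later work. Meyer~\cite{Mey} controls the effective potential to all orders for $\beta^2<8\pi$, and the measure for $\beta^2<\frac67 8\pi$.

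Less is known in infinite volume. Gubinelli and Meyer~\cite{GM} construct the massive model for $\beta^2<6\pi$. Bauerschmidt and Webb~\cite{BW} construct the massless one at $\beta^2=4\pi$, and also its finite-volume correlation functions for $\beta^2<6\pi$. The infinite-volume problem for all $\beta^2<8\pi$ is listed as open in~\cite{Mey,Vih}. A recent preprint of Bhattacharya~\cite{Bha} concerns the endpoint $\beta^2=8\pi$, where the field strength has to be renormalised as well.

The operators $\op_{\mu\nu}=\partial_\mu\phi\,\partial_\nu\phi$ and the stress tensor were constructed by Fr\"ob and Cadamuro~\cite{FC}, in Euclidean signature and, building on Bahns and Rejzner~\cite{BR}, in Lorentzian signature. For $\beta^2<4\pi$ and with an adiabatic cutoff, they renormalise the one-point functions, prove that the termwise renormalised series converge, and show that conservation requires the quantum correction predicted by the form factor programme~\cite{BK02}. Among the problems they leave open are the range $4\pi\le\beta^2<8\pi$, the adiabatic limit, the removal of the cutoffs after summation, and Ward identities. Related results are the operator product expansions of Karrila, Virtanen and Webb~\cite{KVW} for $\beta^2<4\pi$, and the stochastic construction of composite observables by Gubinelli and Paulovics~\cite{GP}.

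In this paper we address these four problems, for all $\beta^2<8\pi$. Let $\phi=\phi_\tau$ be the massless free field with ultraviolet cutoff $\epsilon=\e^{-\tau}$ defined in section~\ref{sec:pre}, and let $\E$ be its expectation. From now on $V=2\epsilon^{-a}\cos\beta\phi$ is normal ordered, and $U=\int gV\dd^2x$. The renormalised operators and the vacuum counterterm are
\begin{equation}\label{eq:ops}
\begin{gathered}
{}[V]=V-\sum_{n\text{ odd},\ n\theta\le a}c_ng^n,\qquad
\mathcal E=\sum_{n\text{ odd},\ n\theta\le a}\frac{c_n}{n+1}\int g^{n+1}\dd^2x,\\
[\op_{\mu\nu}]={:}\partial_\mu\phi\,\partial_\nu\phi{:}+\delta_{\mu\nu}\Big(a\tau\,gV-\sum_{n\ge2\text{ even},\ n\theta\le2}c_n'g^n\Big),\\
\hat T_{\mu\nu}=[\op_{\mu\nu}]-\tfrac12\delta_{\mu\nu}[\op_\rho{}^\rho]+g\Big(1-\frac{\beta^2}{8\pi}\Big)\delta_{\mu\nu}[V].
\end{gathered}
\end{equation}
By a \emph{field} we mean a component of $\partial_\mu\phi$, $[V]$, $[\op_{\mu\nu}]$ or $\hat T_{\mu\nu}$. For $N\ge0$ fields $A_i$ at distinct points $x_i$ we put
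\begin{equation}\label{eq:Z}
Y=A_1(x_1)\cdots A_N(x_N),\qquad
\cZ_\epsilon(\lambda;Y)=\E\big[Y\e^{U-\mathcal E}\big]\Big|_{g\to\lambda g},\qquad\lambda\in\mathbb C .
\end{equation}
Our first result concerns perturbation theory.

\begin{theorem}[Renormalisation]\label{thm:ren}
Let $0<\beta^2<8\pi$. There are constants $c_n,c_n'$, depending only on $\beta$ and on the cutoff, such that for every real $g\in\mathcal S(\R^2)$ and every $Y$ as in~\eqref{eq:Z}, each Taylor coefficient of $\cZ_\epsilon(\lambda;Y)$ at $\lambda=0$ has a finite limit as $\epsilon\to0$.
\end{theorem}

\begin{remark}
For $\beta^2<4\pi$ the sums in~\eqref{eq:ops} are empty, and only the logarithmic counterterm of~\cite{FC} is left. The traceless part of $\op_{\mu\nu}$ never needs a counterterm. The range of $\beta$ is optimal. Indeed, the term of order $g^2$ in the two-point function of $\partial_\mu\phi$ has the form
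\[
\iint g(x)g(y)\,[h(x)-h(y)]\,[h'(x)-h'(y)]\,|x-y|^{-2a}\dd^2x\dd^2y ,
\]
where $h,h'$ are the potentials of the two sources, and this diverges in general for $a\ge2$.
\end{remark}

The series converge, and the cutoff can be removed after they have been summed.

\begin{theorem}[Convergence of the renormalised perturbation series]\label{thm:conv}
Under the assumptions of Theorem~\ref{thm:ren}, $\cZ_\epsilon(\cdot\,;Y)$ converges locally uniformly on $\mathbb C$ to an entire function $\cZ(\cdot\,;Y)$ of order at most $8\pi/(8\pi-\beta^2)$. The bounds are uniform in the $x_i$ as long as their distances are bounded below. The Taylor series of $\cZ$ is the termwise limit of Theorem~\ref{thm:ren}, and its $n$-th coefficient is $O((n!)^{-\gamma})$ for every $\gamma<1-\beta^2/8\pi$. Moreover $\cZ(\lambda;1)>0$ for real $\lambda$, so that
\[
\ev{Y}_g=\cZ(1;Y)/\cZ(1;1)
\]
exists for every real $g\in\mathcal S(\R^2)$.
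\end{theorem}

\begin{remark}
The term of order $2m$ thus decays like $(m!)^{-\gamma'}$ for every $\gamma'<2-\beta^2/4\pi$. The exponent obtained in~\cite{FC} for $\beta^2<4\pi$ is $\min(1,2-\beta^2/2\pi)$.
\end{remark}

The quantum correction to the stress tensor keeps its one-loop form beyond all thresholds.

\begin{theorem}[Conservation and Ward identities]\label{thm:cons}
Let $0<\beta^2<8\pi$, $0\le g\in\mathcal S(\R^2)$ and $v\in C_c^\infty(\R^2;\R^2)$, with $g$ constant in a neighbourhood of $\supp v$. Then
\begin{equation}\label{eq:ward}
\int\partial^\mu v^\nu(z)\,\big\langle\hat T_{\mu\nu}(z)\,Y\big\rangle_g\dd^2z=\sum_{i=1}^Nv^\nu(x_i)\frac{\partial}{\partial x_i^\nu}\ev{Y}_g
\end{equation}
in the sense of distributions on the set of distinct points $x_i\notin\supp\nabla v$.
\end{theorem}

\begin{remark}
Taking $v=0$ near the $x_i$ shows that $\hat T_{\mu\nu}$ is conserved inside all correlation functions. For $N=0$ the integrand is bounded. Approximation in $W^{1,1}$ then extends~\eqref{eq:ward} to Schwartz functions $v$ on whose support $g$ is constant, which is the form stated in~\cite{FC}.
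\end{remark}

Next we remove the adiabatic cutoff. No smallness of the coupling is needed.

\begin{theorem}[Adiabatic limit]\label{thm:ad}
Let $0<\beta^2<8\pi$ and $g_0>0$. Let $g_j\in C_c^\infty(\R^2)$ satisfy $0\le g_j\le g_0$, and $g_j=g_0$ on the ball $B(0,j)$. Then the limits $\ev{Y}_\infty=\lim_j\ev{Y}_{g_j}$ exist and do not depend on the sequence. They are Euclidean covariant and reflection positive, and they satisfy~\eqref{eq:ward} for every $v\in C_c^\infty$. With $C=C(\beta,g_0)$,
\begin{equation}\label{eq:growth}
|\ev{Y}_\infty|\le\big(CN^C\ell^{-3}\big)^N,\qquad \ell=\min\Big(1,\tfrac13\min_{i\ne j}|x_i-x_j|\Big).
\end{equation}
Finally, $\liminf_{y\to x}|x-y|^{2a}\ev{[V](x)[V](y)}_\infty>0$.
\end{theorem}

The bound~\eqref{eq:growth} is strong enough to pass to Lorentzian signature.

\begin{theorem}[The stress tensor in Minkowski space-time]\label{thm:mink}
For $0<\beta^2<8\pi$ and $g_0>0$, the functions $\ev{Y}_\infty$ are the Schwinger functions of fields $\partial_\mu\phi$, $[V]$, $[\op_{\mu\nu}]$ that satisfy the Wightman axioms, with the possible exception of uniqueness of the vacuum. With $\eta=\operatorname{diag}(-1,1)$, the field
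\[
\hat T_{\mu\nu}=[\op_{\mu\nu}]-\tfrac12\eta_{\mu\nu}[\op_\rho{}^\rho]+g_0\Big(1-\frac{\beta^2}{8\pi}\Big)\eta_{\mu\nu}[V]
\]
satisfies the operator identity $\partial^\mu\hat T_{\mu\nu}=0$, and its trace is not a multiple of the identity.
\end{theorem}

Our proofs use Polchinski's flow equation~\cite{Pol,BK87} and the following earlier ideas. Solving the flow equation to finite order and estimating the remainder stochastically is the method of~\cite{LRV,GM,Mey,BRV}; for observables see also~\cite{GP}. The power counting rests on a complex translation in the charged sectors, as in~\cite{DH}, and on charge conjugation in the neutral one, as in~\cite{CHS,Mey,BRV}. For the effective potential it reproves bounds of the kind obtained in~\cite{Mey,BRV}. The correlation inequalities are those of~\cite{Gin,FP78}.

We add two ingredients. The first is a holomorphic large-field cutoff, which makes the drift bounded and allows the representation used in~\cite{Mey} to be extended to complex coupling and to all $\beta^2<8\pi$. The second is an interior estimate for the exact drift (Lemma~\ref{lem:local}), which starts from Gaussian domination and is uniform in the volume.

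Several questions remain. We prove neither clustering nor a mass gap, and we do not define the correlation functions at coinciding points. We work with one family of ultraviolet cutoffs. Theorem~\ref{thm:mink} concerns the vacuum theory at constant coupling; we do not extend to $\beta^2\ge4\pi$ the Lorentzian series of~\cite{FC}, which has an adiabatic cutoff and more general Hadamard states.

As for conventions, $X\lesssim X'$ means $X\le CX'$, where $C$ never depends on $\tau$, on the scales $s,t,u$ or on base points. The Laplacian on $\R^2$ is $\lap$, and $DF[h]$ is the derivative of a functional $F$ in the direction $h$.

\section{Euclidean case}

Since $\hat T_{\mu\nu}$ is a linear combination of the other fields, it needs separate attention only in section~\ref{sec:cons}.

\subsection{Preliminaries}\label{sec:pre}

Fix a real radial $m\in C_c^\infty(B(0,\frac16))$ with $\int m^2=1/2\pi$, and let $\kappa=m*m$. The regularised covariance is
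\begin{equation}\label{eq:cov}
C_\tau(x)=\frac{\tau}{2\pi}+\int_{-\infty}^\tau\big[\kappa(\e^ux)-\kappa(0)\big]\dd u=\frac\tau{2\pi}+C_0(\e^\tau x).
\end{equation}
For $|x|\ge\epsilon$ it equals $C_\infty(x)=-\frac1{2\pi}\ln(\mu|x|)$, with a constant $\mu$ determined by $m$. Hence $\rho_\epsilon=-\lap C_\tau$ is a smooth radial approximate identity supported in $B(0,\epsilon)$.

Let $\phi_0$ be the sum of a constant, uniformly distributed on $[0,2\pi/\beta)$, and an independent smooth centred Gaussian field that vanishes at the origin and has $\E(\phi_0(x)-\phi_0(y))^2=-2C_0(x-y)$. All observables will be invariant under $\phi\to\phi+2\pi/\beta$. On such observables $\phi_0$ is the limit $\Lambda\to0$ of the Gaussian field with covariance $\int_{\ln\Lambda}^0\kappa(\e^ux)\dd u$. Thus the infrared cutoff has already been removed, and the uniform constant imposes neutrality.

For $0\le s<\tau$ let $s_-=\lfloor s\rfloor$ and $s_+=\min(s_-+1,\tau)$. With a white noise $W$ independent of $\phi_0$, we set
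\[
\phi_t(x)=\phi_0(x)+\int_0^t\!\int_{s_-}^{s_+}\!\!\int\frac{\e^um(\e^u(x-y))}{\sqrt{s_+-s_-}}\,W(\mathrm d^2y,\mathrm du,\mathrm ds),\qquad0\le t\le\tau .
\]
This is a martingale for the filtration $\cF_t$ generated by $\phi_0$ and the noise up to time $t$. Its covariance grows at the rate
\[
\dot C_s(x)=\frac1{s_+-s_-}\int_{s_-}^{s_+}\kappa(\e^ux)\dd u ,
\]
which is constant on each interval $[s_-,s_+)$; this will matter in Lemma~\ref{lem:local}. We have $\dot C_s(0)=1/2\pi$, $|\nabla^i\dot C_s|\lesssim\e^{is}$ and $\dot C_s(x)=0$ for $|x|\ge\e^{-s}$. The noise at $(y,s)$ affects the field only within distance $\e^{-s}/2$ of $y$. We write $C_{t,s}=\int_t^s\dot C_u\dd u$ and $C_t=C_\tau-C_{t,\tau}$, so that $|\nabla^iC_t|\lesssim\e^{it}$ for $i\ge1$.

Let $\xi_s$ be a centred Gaussian field with covariance $\dot C_s$, and define
\[
P_{t,s}F(\phi)=\E F(\phi+\phi_s-\phi_t),\quad
\cL=\partial_t+\tfrac12\E D^2[\xi_t,\xi_t],\quad
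Q_t(F,F')=\E\,DF[\xi_t]\,DF'[\xi_t].
\]

We now introduce norms. Given an integer $p$ and a complex $\phi\in C^1$, put
\[
|\phi|_{x,t}=\e^{-t}\sup_{B(x,p\e^{-t})}|\nabla\phi|,\qquad\|\phi\|_{x,t}=|\phi(x)|+|\phi|_{x,t}.
\]
By Sobolev embedding, all moments of $|\phi_s|_{x,s}$, of $|\phi_s-\phi_t|_{x,s}$ for $t\le s$, and of $\|\xi_s\|_{x,s}$ are bounded uniformly. The same holds with higher derivatives, rescaled in the same way. We call $F$ \emph{local at $(x,t)$} if
\[
F(\phi)=\sum_{|k|\le p}\e^{\ii k\beta\phi(x)}F_k(\phi),\qquad
\|F\|_t=\max_k\sup_\phi\frac{|F_k(\phi)|}{(1+|\phi|_{x,t})^p\exp(p|\operatorname{Im}\phi|_{x,t})}<\infty ,
\]
where each $F_k$ is an entire function of the restriction of $\nabla\phi$ to $B(x,p\e^{-t})$. The \emph{constant part} of $F$ is $c(F)=F_0(0)$, and $F^\circ=F-c(F)$.

Raising $p$ does not increase the norm. We let $p$ grow from line to line, by amounts that depend only on the order in perturbation theory. With this convention the norm is submultiplicative up to a constant, and moving the base point by $O(\e^{-t})$ changes it by at most a constant factor.

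\begin{lemma}\label{lem:lin}
Let $F$ be local at $(x,s)$ and let $0\le t\le s$.
\begin{itemize}
\item[(a)] $P_{t,s}F$ is local at $(x,t)$, and $\|P_{t,s}F\|_t\lesssim\|F\|_s$. If $F$ is even in $\phi$, then
\[
\|(P_{t,s}F)^\circ\|_t\lesssim\e^{-a(s-t)}\|F^\circ\|_s .
\]
If $F$ is odd, the same holds with $\min(a,1)$ in place of $a$.
\item[(b)] For $i\ge1$, $\|D^iF[h_1,\dots,h_i]\|_s\lesssim\|F^\circ\|_s\prod_j\|h_j\|_{x,s}$. If $F'$ is local at $(x',s)$, then $Q_s(F,F')$ vanishes for $|x-x'|>(2p+1)\e^{-s}$. Otherwise it is local at $(x,s)$, with norm $\lesssim\|F^\circ\|_s\|F'^\circ\|_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta=\phi_s-\phi_t$. The Cameron--Martin formula, continued analytically to an imaginary shift, gives
\[
(P_{t,s}F)_k(\phi)=\e^{-k^2a(s-t)}\,\E F_k\big(\phi+\zeta+\ii k\beta C_{t,s}(\cdot-x)\big).
\]
We have $|C_{t,s}(\cdot-x)|_{x,s}\lesssim1$ and $|\phi|_{x,s}\le\e^{-(s-t)}|\phi|_{x,t}$. This proves the first bound, and the gain $\e^{-a(s-t)}$ for $k\ne0$.

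For $k=0$ consider $H(\phi)=\E[F_0(\phi+\zeta)-F_0(0)]$, which has norm $\lesssim\|F^\circ\|_s$ at scale $s$. If $F$ is even, so is $H$, and
\[
|H(\phi)-H(0)|\lesssim\|F^\circ\|_s\,|\phi|_{x,s}^2\,(1+|\phi|_{x,s})^p\exp(p|\operatorname{Im}\phi|_{x,s}).
\]
For $|\phi|_{x,s}\ge1$ this is trivial. Otherwise it is the Schwarz lemma for the even function $z\mapsto H(z\phi/|\phi|_{x,s})$ on the unit disc. The factor $|\phi|_{x,s}^2$ yields the gain $\e^{-2(s-t)}\le\e^{-a(s-t)}$. If $F$ is odd, one power of $|\phi|_{x,s}$ is gained in the same way.

The bound on derivatives in (b) is Cauchy's estimate. It implies the bound on $Q_s$, and $Q_s$ vanishes in the stated case because the restrictions of $\xi_s$ to the two balls are independent.
\end{proof}

For an observable $w$ that is local at $(x,\tau)$, we define the formal power series in $g$
\[
w_t=\frac{P_{t,\tau}(w\e^U)}{P_{t,\tau}\e^U}=\sum_{n\ge0}w_{n,t},\qquad
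U_t=\ln P_{t,\tau}\e^{U-\mathcal E}=\sum_{n\ge1}U_{n,t},
\]
where $n$ is the degree in $g$. A superscript $K$ denotes the sum over $n\le K$. Since $\cL P_{t,\tau}=0$, we have $\cL w_t=-Q_t(w_t,U_t)$, and therefore
\begin{equation}\label{eq:flow}
w_{n,t}=P_{t,\tau}w_{n,\tau}+\int_t^\tau P_{t,s}S_{n,s}\dd s,\qquad S_{n,s}=\sum_{j<n}Q_s(w_{j,s},U_{n-j,s}).
\end{equation}
Differentiating $U_t$ with respect to a factor in front of $g$, and using the form of $\mathcal E$, gives
\begin{equation}\label{eq:u}
U_{n,t}=\int u_{n,t}(x)\dd^2x,\quad u_{n,t}=\frac gn[V]_{n-1,t},\quad
\cL u_{n,t}(x)=-\sum_{j+l=n}\frac jn\,Q_t(u_{j,t}(x),U_{l,t}).
\end{equation}
Constants subtracted from $w$ or $U$ do not affect $S_{n,s}$.

\subsection{Proof of theorem~\ref{thm:ren} (Renormalisation)}

We assign the dimensions $d=1,a,2$ to $\partial_\mu\phi$, $[V]$ and $[\op_{\mu\nu}]$.

\begin{lemma}\label{lem:power}
Let $g$ be complex. For the observables below, $w_{n,t}$ is local at $(x,t)$ and depends on $g$ only in $B(x,p\e^{-t})$. Let $G$ bound $|g|$ on this ball.
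\begin{itemize}
\item[(a)] For $w=\partial_\mu\phi(x)$ or $[V](x)$ we have $\|w^\circ_{n,t}\|_t\lesssim G^n\e^{(d-n\theta)t}$. For $w=[\op_{\mu\nu}](x)$ the same holds with an extra factor $1+t$, if $G$ also bounds $\e^{-t}|\nabla g|$.
\item[(b)] Let $w=w_{0,\tau}$ be even and local at $(x,\tau)$, with $\|w^\circ_{0,t}\|_t\le A\e^{dt}$ for all $t\le\tau$ and some $d<2$. Then $\|w^\circ_{n,t}\|_t\lesssim AG^n\e^{(d-n\theta)t}$.
\item[(c)] One can choose $c_n,c_n'$ such that, if $G\ge\|g\|_{C^2(B(x,p))}$, the three fields in (a) satisfy
\[
\|w_{n,t}\|_t\lesssim(1+t)^2G^n\e^{(d-n\theta)t},
\]
and $w_{n,t}(\phi)$ converges as $\tau\to\infty$ for all $t$ and $\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $n$ and treat $[V]$ first, starting from $V_{0,t}=2\e^{at}\cos\beta\phi(x)$. The bound for $[V]_{l-1}$ gives
\begin{equation}\label{eq:ubound}
\|u^\circ_{l,s}(x')\|_s\lesssim|g(x')|\,G^{l-1}\e^{(2-l\theta)s}.
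\end{equation}
By Lemma~\ref{lem:lin}(b), only points $x'$ in a ball of area $O(\e^{-2s})$ contribute to $S_{n,s}$. Hence $\|S_{n,s}\|_s\lesssim G^n\e^{(d-n\theta)s}$. As $w_{n,\tau}$ is constant for $n\ge1$, \eqref{eq:flow} and Lemma~\ref{lem:lin}(a) give
\begin{equation}\label{eq:duh}
\|w^\circ_{n,t}\|_t\lesssim G^n\int_t^\tau\e^{-a(s-t)}\e^{(d-n\theta)s}\dd s\lesssim G^n\e^{(d-n\theta)t},
\end{equation}
because $d-n\theta-a=d-2-(n-1)\theta<0$. The same argument proves (b). It also applies to the odd field $\partial_\mu\phi$, since $1-n\theta-\min(a,1)<0$ for $n\ge1$.

For $[\op_{\mu\nu}]$ the exponent in~\eqref{eq:duh} is negative for $n\ge2$, so that only the first two orders need to be computed. We have $w_{0,t}=\partial_\mu\phi\,\partial_\nu\phi+\partial_\mu\partial_\nu C_t(0)$. Writing $\Gamma=C_{t,\tau}(x-y)$,
\begin{multline*}
w_{1,t}=a\tau\delta_{\mu\nu}g(x)V_{0,t}(x)\\
+\e^{at}\sum_\pm\int g(y)\e^{\pm\ii\beta\phi(y)}\Big[\pm\ii\beta\big(\partial_\mu\phi(x)\partial_\nu\Gamma+\partial_\nu\phi(x)\partial_\mu\Gamma\big)-\beta^2\partial_\mu\Gamma\,\partial_\nu\Gamma\Big]\dd^2y .
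\end{multline*}
Here $\nabla\Gamma=\nabla C_\tau-\nabla C_t$ vanishes for $|x-y|\ge\e^{-t}$. By~\eqref{eq:cov}, $|\nabla\Gamma|\lesssim|x-y|^{-1}$ and
\[
\beta^2\int\partial_\mu\Gamma\,\partial_\nu\Gamma\dd^2y=a(\tau-t)\delta_{\mu\nu}+O(1),
\]
where the $O(1)$ term converges as $\tau\to\infty$. In the last term of $w_{1,t}$ we replace $g(y)\e^{\pm\ii\beta\phi(y)}$ by its value at $x$. The error carries a factor $\e^t|x-y|$ and is integrable, and the main part cancels the term proportional to $\tau$. Thus $w_{1,t}$ converges and $\|w_{1,t}\|_t\lesssim(1+t)G\e^{at}$. Since $a=2-\theta$, this completes (a).

It remains to control the constant parts. They vanish for $\partial_\mu\phi$, for $[V]$ at even orders and for $[\op_{\mu\nu}]$ at odd orders, by parity or because only odd charges $k$ occur. In the other cases with $n\ge1$ and $n\theta>d$, we have $c(w_{n,t})=\int_t^\tau c(P_{t,s}S_{n,s})\dd s$, which obeys the bound in (c).

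If $n\ge1$ and $n\theta\le d$, let $\gamma_s(g)=c(P_{0,s}S_{n,s})$. We define $c_n$, respectively $c_n'\delta_{\mu\nu}$, as $\int_0^\tau\gamma_s(1)\dd s$; the tensor structure follows from rotation invariance. Then
\begin{equation}\label{eq:const}
c(w_{n,0})=\int_0^\tau\big[\gamma_s(g)-\gamma_s(g(x))\big]\dd s .
\end{equation}
The functional $\gamma_s$ is a homogeneous polynomial of degree $n$, bounded by $C(1+s)\e^{(d-n\theta)s}\|g\|_{x,s}^n$ and invariant under the reflection $y\mapsto2x-y$. Write $g=g(x)+g_1+g_2$, with $g_1$ the linear Taylor term. Then $\|g_1\|_{x,s}\lesssim G\e^{-s}$ and $\|g_2\|_{x,s}\lesssim G\e^{-2s}$, and the reflection removes the term of first order in $g_1$. By Cauchy's estimate the integrand in~\eqref{eq:const} is $\lesssim G^n(1+s)\e^{(d-2-n\theta)s}$, which is integrable. The identity
\[
w_{n,0}=P_{0,t}w_{n,t}+\int_0^tP_{0,s}S_{n,s}\dd s
\]
now expresses $c(w_{n,t})$ through quantities that we have bounded, and gives the estimate in (c).

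Convergence as $\tau\to\infty$ follows by the same induction. Pointwise convergence of the lower orders implies that of their derivatives, by Cauchy's formula, and all the integrals above have majorants independent of $\tau$.
\end{proof}

We prove the theorem with an additional bounded $\cF_{t_1}$-measurable factor $F$ inside the expectation~\eqref{eq:Z}; this is needed in section~\ref{sec:ad}. Fix an order $n$, and take $t\ge t_1$ so large that $(2p+1)\e^{-t}$ is smaller than all distances $|x_i-x_j|$. For $s\ge t$, the form $Q_s$ then vanishes between coefficients of order at most $n$ that belong to different points. Consequently $\prod_i(A_i)_s(x_i)\,\e^{U_s}$ is annihilated by $\cL$ up to order $n$, and to this order
\[
\E\big[FY\e^{U-\mathcal E}\big]=\E\Big[F\prod_i(A_i)_t(x_i)\,\e^{U_t}\Big],
\]
with the right-hand side evaluated at $\phi_t$. Its coefficients converge by Lemma~\ref{lem:power}(c), \eqref{eq:u} and dominated convergence. \qed

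\subsection{Proof of theorem~\ref{thm:conv} (Convergence)}

We keep the factor $F$ and absorb $\lambda$ into $g$. Put $G=\max(1,\|g\|_{C^2})$ and $\omega=|g|/G$. Then $\omega\le1$, and $\|\omega\|_{L^1}$ is bounded uniformly in $\lambda$. Fix $\sigma\in(0,\theta)$. We will show that
\begin{equation}\label{eq:main}
\big|\E[FY\e^{U-\mathcal E}]\big|\le\exp\big(C(1+t_0)^2\e^{2t_0}\big)\quad\text{for }\tau\ge t_0=\max\Big(t_*,\frac{\ln G}{\theta-\sigma}\Big).
\end{equation}
Here $C$ and $t_*\ge t_1$ depend only on $\beta,\sigma,N,F$, on a bound for $\|\omega\|_{L^1}$ and on the smallest distance between the $x_i$. We increase $t_*$ finitely many times below. By approximation at fixed $\tau$ we may assume that $g$ has compact support.

For $t\ge t_0$ we have $G\e^{-\theta t}\le\e^{-\sigma t}$. So by Lemma~\ref{lem:power}, for each of the fields $w=A_i(x_i)$,
\begin{equation}\label{eq:small}
\begin{gathered}
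\|u^\circ_{n,t}(x)\|_t+\|\partial_tu_{n,t}(x)\|_t\lesssim\omega(x)\e^{(2-n\sigma)t},\\
|c(u_{n,t}(x))|\lesssim\omega(x)(1+t)^2\e^{2t},\qquad\|w_{n,t}\|_t\lesssim\e^{(3-n\sigma)t}.
\end{gathered}
\end{equation}
The bound on $\partial_tu_{n,t}$ comes from~\eqref{eq:u}. Choose $K$ with $K\sigma\ge3N+4$, and $p$ large enough for all functionals in~\eqref{eq:small} with $n\le K$. Let $\eta=\sigma/2p$, and choose an integer $L$ with $L\eta\ge3N+4$. Then $U^K_\tau=U-\mathcal E$ and $w^K_\tau=w$.

\paragraph{A holomorphic large-field cutoff.}
For integer $j$ set
\[
I_j(x;\phi)=\sum_{i=1}^3\e^{(2-2i)j}\int_{B(x,3p\e^{-j})}\nabla^i\phi\cdot\nabla^i\phi\dd^2y,\qquad
\chi_j=\frac1{1+(\e^{-2\eta j}I_j)^L},
\]
without complex conjugation. Define $\chi_t$ for real $t$ by linear interpolation. We measure the size of a field by the seminorm $\fn_t$, where
\[
\fn_t(x;\phi)^2=\sum_{i=1}^3\e^{(2-2i)t}\int_{B(x,20p\e^{-t})}|\nabla^i\operatorname{Re}\phi|^2\dd^2y .
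\]
Let $\Sigma_t(b)$ be the strip of complex $C^3$ fields with $|\nabla^i\operatorname{Im}\phi|\le b\e^{it}$ for $0\le i\le3$.

Take $\phi\in\Sigma_t(2)$ and $|j-t|\le1$, and write $z=\e^{-2\eta j}I_j(\phi)$ and $z_0=\e^{-2\eta j}I_j(\operatorname{Re}\phi)\ge0$. Then $|z^L-z_0^L|\lesssim\e^{-\eta t}(1+z_0)^L$. For large $t_*$ it follows that $|1+z^L|\ge\frac12(1+z_0^L)$, so $\chi_t$ is holomorphic on the strip. Sobolev embedding gives $1+|\phi|_{x,t}\lesssim\e^{\eta t}(1+z_0)^{1/2}$. Hence for every $H$ that is local at $(x,t)$,
\begin{equation}\label{eq:chi}
|\chi_tH|\lesssim\e^{\sigma t/2}\|H\|_t,\qquad
|(1-\chi_t)H|\lesssim\e^{-2L\eta t}(1+\fn_t)^{2L+p}\|H\|_t ,
\end{equation}
and $(\partial_t\chi_t)H$ obeys both bounds. By Cauchy's estimate, on $\Sigma_t(1)$ the same bounds hold for derivatives in directions whose rescaled $C^3$ norm is bounded.

We define the truncated potential by
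\[
\bar u_{n,t}=c(u_{n,t})+\chi_tu^\circ_{n,t},\quad\bar U_{n,t}=\int\bar u_{n,t}\dd^2x,\quad
\bar U_t=\sum_{n\le K}\bar U_{n,t},\quad\Theta_t=U^K_t-\bar U_t .
\]
Its defect in the flow equation is $\cR_t=\cL\bar U_t+\frac12Q_t(\bar U_t,\bar U_t)=\int r_t(x)\dd^2x$, where
\[
r_t(x)=\sum_{n\le K}\cL\bar u_{n,t}(x)+\sum_{j,l\le K}\frac j{j+l}\,Q_t(\bar u_{j,t}(x),\bar U_{l,t}).
\]
On $\Sigma_t(1)$ we have the two bounds
\begin{align}
|r_t(x)|&\lesssim\omega(x)\,\e^{2t},\label{eq:r1}\\
|r_t(x)|&\lesssim\omega(x)\,\e^{2t}\Big[\e^{-K\sigma t}(1+\fn_t)^{2p}+\e^{-2L\eta t}(1+\fn_t)^{2L+2p}\Big].\label{eq:r2}
\end{align}
The first follows term by term from~\eqref{eq:small} and the first bound in~\eqref{eq:chi}. For the second, replace $\chi_t$ by $1$. By~\eqref{eq:u}, only the terms with $j+l>K$ then survive, and the error of the replacement is controlled by the second bound in~\eqref{eq:chi}. The density $(1-\chi_\tau)gV$ of $\Theta_\tau$ also satisfies~\eqref{eq:r1} and~\eqref{eq:r2}, with $t=\tau$.

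\paragraph{A complex drift.}
Let $\bar b_t(\phi)(y)=D\bar U_t(\phi)[\dot C_t(y-\cdot)]$. On $\Sigma_t(1)$ it is Lipschitz in the $C^3$ norm, and $|\nabla^i\bar b_t|\lesssim\e^{it}\e^{-\sigma t/2}$ for $i\le3$. For large $t_*$ the equation
\[
X_t=\phi_t+\int_{t_0}^t\bar b_s(X_s)\dd s,\qquad t_0\le t\le\tau,
\]
therefore has a unique adapted solution, and $|\nabla^i(X_t-\phi_t)|\le\frac12\e^{it}$. In particular $X_t$ never leaves the strip, and $\fn_t(x;X_t)=\fn_t(x;\phi_t)+O(1)$ has uniformly bounded moments.

Put $\cW_t=\exp\int_{t_0}^t\cR_s(X_s)\dd s$. The function $f_t=\e^{-\bar U_t}P_{t,\tau}(Y\e^{U-\mathcal E})$ is holomorphic on the strip and satisfies $\cL f_t+Q_t(f_t,\bar U_t)+\cR_tf_t=0$. By It\^o's formula $f_t(X_t)\cW_t$ is a local martingale. It is a martingale, because for fixed $\tau$ all integrands are bounded by polynomials in Gaussian norms. Thus
\begin{equation}\label{eq:FK}
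\E\big[FY\e^{U-\mathcal E}\big]=\E\Big[F\,\e^{\bar U_{t_0}(\phi_{t_0})}\,Y(X_\tau)\,\e^{\Theta_\tau(X_\tau)}\,\cW_\tau\Big].
\end{equation}

\paragraph{Exponential integrability.}
Let $\mathcal A=|\Theta_\tau(X_\tau)|+\int_{t_0}^\tau|\cR_t(X_t)|\dd t$. We claim that
\begin{equation}\label{eq:expint}
\E\,\e^{2\mathcal A}\lesssim1 .
\end{equation}
Where $\fn_t(x;X_t)\le\e^{\eta t/2}$, the bound~\eqref{eq:r2} gives $|r_t(x)|\lesssim\omega(x)\e^{-t}$. Elsewhere we have $\fn_t(x;\phi_t)\ge\frac12\e^{\eta t/2}$ and use~\eqref{eq:r1}. Therefore
\[
|\cR_t(X_t)|\lesssim\e^{-t}+\e^{-\eta t}\Phi_t^2,\qquad
\Phi_t^2=\e^{2t}\int\omega(x)\big(\fn_t(x;\phi_t)-\tfrac14\e^{\eta t/2}\big)_+^2\dd^2x ,
\]
and likewise for $\Theta_\tau$. The moment bounds on $\fn_t$ give $\E\Phi_t^2\lesssim1$.

Shifting $\phi_t$ by $h$ changes $\Phi_t$ by at most $C\big(\sum_{i=1}^3\e^{(2-2i)t}\|\nabla^ih\|_{L^2}^2\big)^{1/2}$. This is bounded by a constant times the Cameron--Martin norm of $h$. Indeed, the covariance of $\phi_t$ is dominated by that at the next point $t_+$ of the grid, and $-\lap C_{t_+}$ is a smooth approximate identity at scale $\e^{-t_+}$. Thus $(-\lap)^iC_t\lesssim\e^{(2i-2)t}$ as operators on $L^2$. Gaussian concentration now yields $\E\,\e^{c\Phi_t^2}\lesssim1$, with $c>0$ independent of $t$ and $t_*$.

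The measure $\e^{-\eta t}\dd t+\e^{-\eta\tau}\delta_\tau$ on $[t_0,\tau]$ has arbitrarily small mass when $t_*$ is large. Jensen's inequality with respect to this measure proves~\eqref{eq:expint}.

\paragraph{The insertions.}
Let $Y_t=\prod_i(A_i)^K_t(x_i)$, and take $t_*$ so large that $Q_t$ vanishes between different factors. For one factor $w$,
\[
\cL w^K_t+Q_t(w^K_t,\bar U_t)=\sum_{j,l\le K,\ j+l>K}Q_t(w_{j,t},U_{l,t})-Q_t(w^K_t,\Theta_t).
\]
Evaluate everything at $X_t$. By~\eqref{eq:small}, \eqref{eq:chi} and~\eqref{eq:r2}, in every $L^q$,
\[
Y_t=O(\e^{3Nt}),\qquad\cL Y_t+Q_t(Y_t,\bar U_t)=O(\e^{-t}),\qquad\cR_t,\ \Theta_t=O(\e^{-(3N+1)t}).
\]
The process $Y_t(X_t)\cW_t$ has drift $\cW_t[\cL Y_t+Q_t(Y_t,\bar U_t)+\cR_tY_t]$, which is $O(\e^{-t})$ in $L^1$ by~\eqref{eq:expint}. Also $|(\e^{\Theta_\tau}-1)\cW_\tau|\le|\Theta_\tau|\e^{\mathcal A}$. Hence the conditional expectation of $Y(X_\tau)\e^{\Theta_\tau}\cW_\tau$ given $\cF_{t_0}$ is $O(\e^{3Nt_0})$ in $L^1$. Since $|\bar U_{t_0}|\lesssim(1+t_0)^2\e^{2t_0}$, formula~\eqref{eq:FK} gives~\eqref{eq:main}.

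\paragraph{Conclusion.}
By~\eqref{eq:main} the entire functions $\cZ_\epsilon$ are bounded on each disc, uniformly for small $\epsilon$. Their Taylor coefficients converge by Theorem~\ref{thm:ren}, so they converge locally uniformly. The limit has order at most $2/(\theta-\sigma)$ for every $\sigma>0$, hence at most $2/\theta=8\pi/(8\pi-\beta^2)$. The bound on the coefficients follows from Cauchy's inequality. For real $g$ and $F=Y=1$, everything in~\eqref{eq:FK} is real. Jensen's inequality then bounds the expectation below by $\exp(-\sup|\bar U_{t_0}|-\E\mathcal A)$, uniformly in $\tau$. \qed

\subsection{Proof of theorem~\ref{thm:cons} (Conservation)}\label{sec:cons}

In this section $g$ is integrable with $0\le g\le G$. Constants may depend on $G$, but not on $\|g\|_{L^1}$. We write $\ev{\,\cdot\,}=\E[\,\cdot\,\e^U]/\E\,\e^U$ for the interacting expectation at finite $\tau$, and all $L^q$ norms refer to it. We first recall two inequalities from~\cite{Gin,FP78}, with their short proofs.

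\begin{lemma}\label{lem:corr}
\begin{itemize}
\item[(a)] Let $\Xi$ be a real linear functional of $W$ and $\nabla\phi_0$. Then $\ev{\e^\Xi}\le\e^{\E\Xi^2/2}$, and hence $\|\Xi\|_{L^q}\lesssim(q\,\E\Xi^2)^{1/2}$.
\item[(b)] For $J=\beta\sum_in_i\delta_{y_i}$ with $n_i\in\mathbb Z$, the expectation $\ev{\cos\phi_t(J)}$ is non-decreasing in $g$, and $\ev{\sin\phi_t(J)}=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\E[\e^\Xi\e^{U(\phi)}]=\e^{\E\Xi^2/2}\,\E\,\e^{U(\phi+h)}$ with a real $h$. The expansion of $\E\,\e^U$ as a Coulomb gas has non-negative weights, and the shift by $h$ multiplies them by phases. This proves (a).

For (b), restore the infrared cutoff $\Lambda$ and take an independent copy $\phi'$ of the process. Then $\phi\pm\phi'$ are independent and have the same law. The formulas for $\cos\alpha\pm\cos\alpha'$ show that every term in the expansion of
\[
\E\Big[\big(\cos\phi_t(J)-\cos\phi'_t(J)\big)\big(V(\phi(z))-V(\phi'(z))\big)\e^{U(\phi)+U(\phi')}\Big]
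\]
is a non-negative multiple of some $\E[f(\phi+\phi')f(\phi-\phi')]=(\E f)^2$. So the derivative with respect to $g(z)$ is non-negative. Now let $\Lambda\to0$. The sine has mean zero by symmetry.
\end{proof}

By (a) and Sobolev embedding, $|\phi_s|_{x,s}$ has $L^q$ norm $\lesssim\sqrt q$, uniformly in $\tau$ and $g$.

Let $\ell\le1$ and let $x_1,\dots,x_N$ have mutual distances at least $3\ell$. Let $\cG_t$ be generated by $\cF_t$ and by the noise, at all times, at the points outside $\bigcup_iB(x_i,\ell)$. The next lemma says that perturbation theory is accurate at small scales, whatever happens outside these balls.

\begin{lemma}\label{lem:local}
Let $M\ge4$ and $K\theta\ge M$. There are $r_0$ and $C$, independent of $N$ and $\ell$, with the following property. Let $\ln(r_0/\ell)\le t\le\tau$. Let $w^{(i)}$ be local at $(x_i,\tau)$ and of degree at most $K$ in $g$, with
\[
\|(w^{(i)}_{n,s})^\circ\|_s\le\alpha_i\,\e^{(3-n\theta)s}\qquad(n\le K,\ t\le s\le\tau).
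\]
Then $\langle\prod_iw^{(i)}\rangle=\langle\prod_i\langle w^{(i)}|\cG_t\rangle\rangle$, and for all $q\ge2$
\begin{equation}\label{eq:local}
\big\|\langle w^{(i)}|\cG_t\rangle-w^{(i),K}_t(\phi_t)\big\|_{L^q}\le C\alpha_i\,q^C\,\e^{3t}\,(\e^t\ell)^{-M}.
\end{equation}
\end{lemma}

\begin{proof}
Given $\cG_t$, the value $\phi_\tau(y)$ depends on the remaining noise in at most one ball. So $\e^U$ factorises over the balls, which are therefore conditionally independent. This proves the first assertion.

Let $\varrho(y)$ be the distance from $y$ to the complement of the balls. If $\varrho(y)\ge\e^{-s}$, the increments of $\phi(y)$ after time $s$ involve only noise inside the balls. By the Clark--Ocone formula and Girsanov's theorem, under $\ev{\,\cdot\,}$ and in the filtration $\cG$ the process $\phi_s(y)$ has the drift
\[
b_s(y)=\big\langle DU[\dot C_s(y-\cdot)]\,\big|\,\cG_s\big\rangle .
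\]
We compare it with its perturbative approximation, and set
\[
R_s(y)=b_s(y)-DU^K_s(\phi_s)[\dot C_s(y-\cdot)],\qquad
R^*_s(y)=\max_{i\le3}\big\|\e^{-is}\nabla^iR_s(y)\big\|_{L^q}.
\]
By Sobolev embedding, the $L^q$ norm of $\|R_s\|_{x,s}$ is $\lesssim\sup_{B(x,p\e^{-s})}R^*_s$, with a constant independent of $q$.

\emph{An a priori bound.} Since $\dot C$ is constant on $[s,s_+)$, Gaussian integration by parts conditionally on $\cG_s$ gives
\[
(s_+-s)\,b_s(y)=\big\langle\phi_{s_+}(y)-\phi_s(y)\,\big|\,\cG_s\big\rangle .
\]
We apply Lemma~\ref{lem:corr}(a) to this identity and its derivatives in $y$, and~\eqref{eq:ubound} to the perturbative drift. The result is
\begin{equation}\label{eq:apriori}
R^*_s(y)\lesssim q^C\psi(s),\qquad\psi(s)=(s_+-s)^{-1/2},\qquad\text{if }\varrho(y)\ge\e^{-s}.
\end{equation}
The function $\psi\ge1$ has uniformly bounded integrals over unit intervals.

\emph{Improving the bound.} Let $h=\e^{-is}\nabla_y^i\dot C_s(y-\cdot)$ with $i\le3$. For $u\ge s$, the functional $DU^K_u[h]$ depends only on the field in $B(y,(2p+1)\e^{-s})$. Take $r_0=4p+4$ and suppose that $\varrho(y)\ge r_0\e^{-s}$. Then $\varrho\ge\varrho(y)/2\ge\e^{-s}$ on this ball. It\^o's formula for $u\mapsto DU^K_u(\phi_u)[h]$ gives
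\[
\e^{-is}\nabla^iR_s(y)=\Big\langle\int_s^\tau\big(D\cR^K_u[h]+D^2U^K_u[h,R_u]\big)\dd u\,\Big|\,\cG_s\Big\rangle,\quad
\cR_u^K=\tfrac12\!\!\sum_{\substack{j,l\le K\\ j+l>K}}\!\!Q_u(U_{j,u},U_{l,u}).
\]
Put $\Pi_u(x)=(1+|\phi_u|_{x,u})^p$. By~\eqref{eq:ubound} and Lemma~\ref{lem:lin}(b), the integrand is bounded by
\[
C\int_{|x-y|\le(p+1)\e^{-s}}\e^{2u}\,\Pi_u(x)\Big(\e^{-Mu}+\e^{-\theta u}\|R_u\|_{x,u}\Big)\dd^2x .
\]
In the second term we distinguish whether or not $\Pi_u(x)\le\e^{\theta u/2}$. By Lemma~\ref{lem:corr}(a) and Markov's inequality, the restriction of $\Pi_u(x)$ to the event $\Pi_u(x)>\e^{\theta u/2}$ has $L^{2q}$ norm $\lesssim q^C\e^{-Mu}$. On this event we use H\"older's inequality and~\eqref{eq:apriori} with $2q$ in place of $q$. We obtain
\[
R^*_s(y)\lesssim q^C\e^{-Ms}+\int_s^\tau\e^{2(u-s)}\,\e^{-\theta u/2}\sup_{\varrho(y')\ge\varrho(y)/2}R^*_u(y')\dd u ,
\]
where the constant in front of the integral does not depend on $q$.

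Now let $\bar R_s=\sup_{\varrho(y)\ge\e^{-s}}(\e^s\varrho(y))^MR^*_s(y)$. We use the last inequality where $\e^s\varrho(y)\ge r_0$, and~\eqref{eq:apriori} elsewhere. As $M\ge2$ and $\varrho\le1$, this gives
\[
\bar R_s\lesssim q^C\psi(s)+\int_s^\tau\e^{-\theta u/2}\bar R_u\dd u .
\]
The function $\bar R$ is integrable by~\eqref{eq:apriori}, so Gronwall's lemma yields $\bar R_s\lesssim q^C\psi(s)$.

\emph{The observable.} Let $w=w^{(i)}$. For $s\ge t$ the process $w^K_s(\phi_s)$ has the drift
\[
\sum_{j,l\le K,\ j+l>K}Q_s(w_{j,s},U_{l,s})+Dw^K_s[R_s].
\]
It involves only points with $\varrho\ge\ell/2$, so its $L^q$ norm is $\lesssim\alpha_iq^C\psi(s)\e^{3s}(\e^s\ell)^{-M}$. Integration over $s\in[t,\tau]$ gives~\eqref{eq:local}.
\end{proof}

Taking $M=4$ and $t=\ln(r_0/\ell)$ in the lemma, H\"older's inequality gives
\begin{equation}\label{eq:prod}
\Big|\Big\langle\prod_{i=1}^Nw^{(i)}\Big\rangle\Big|\le\prod_{i=1}^NCN^C\Big(\alpha_i\ell^{-3}+\big|c(w^{(i),K}_t)\big|\Big).
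\end{equation}
By Lemma~\ref{lem:power}(c), each factor that comes from one of our fields is $\lesssim N^C\ell^{-3}$.

We turn to the Ward identity. Let $g=g_0$ near $\supp v$, and let the $x_i$ vary in a compact set of distinct points outside $\supp\nabla v$. We take $\epsilon$ small compared with all the distances involved. Gaussian integration by parts reads
\begin{equation}\label{eq:ibp}
\E[-\lap\phi(y)\,H]=\E\,DH[\rho_\epsilon(y-\cdot)] .
\end{equation}
The tensor $t_{\mu\nu}=\partial_\mu\phi\,\partial_\nu\phi-\frac12\delta_{\mu\nu}(\partial\phi)^2$ satisfies $\partial^\mu t_{\mu\nu}=\lap\phi\,\partial_\nu\phi$. Put $\Psi=Y\e^U$. From~\eqref{eq:ibp} and $\nabla\rho_\epsilon(0)=0$,
\[
\E\Big[\Psi\int\partial^\mu v^\nu t_{\mu\nu}\dd^2z\Big]=\E\,D\Psi[\rho_\epsilon*(v\cdot\nabla\phi)] .
\]
The function $\Gamma_\epsilon=C_\infty-C_\tau$ is supported in $B(0,\epsilon)$, and $\lap\Gamma_\epsilon=\rho_\epsilon-\delta$. We can therefore decompose
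\[
\rho_\epsilon*(v\cdot\nabla\phi)=v\cdot\nabla\phi+h_v+v\cdot\nabla\Gamma_\epsilon*\lap\phi,\qquad
h_v(z)=\int\rho_\epsilon(z-y)\,[v(y)-v(z)]\cdot\nabla\phi(y)\dd^2y .
\]
The first term contributes $\e^U\big(\sum_iv(x_i)\cdot\partial_{x_i}Y-g_0Y\int V\dv v\big)$. The second vanishes near the $x_i$ and so acts only on $\e^U$.

To the third term we apply~\eqref{eq:ibp} once more. With the even kernel $k_\epsilon=\Gamma_\epsilon*\rho_\epsilon=k_1(\cdot/\epsilon)$, symmetrisation gives
\[
-\frac12\iint[v(z)-v(y)]\cdot\nabla k_\epsilon(z-y)\;\E\frac{\delta^2\Psi}{\delta\phi(z)\,\delta\phi(y)}\dd^2z\dd^2y .
\]
The kernel here vanishes on the diagonal, and also when $z$ or $y$ is near an $x_i$. The constant counterterms in $\hat T_{\mu\nu}$ drop out because $\int\dv v=0$. Writing $V'=-2\beta\epsilon^{-a}\sin\beta\phi$ and using $\beta^2/8\pi=a/2$, we arrive at the exact identity
\begin{equation}\label{eq:exact}
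\int\partial^\mu v^\nu\big\langle\hat T_{\mu\nu}(z)Y\big\rangle\dd^2z-\sum_iv(x_i)\cdot\partial_{x_i}\ev{Y}=\int\ev{B(z)Y}\dd^2z ,
\end{equation}
where $B=B_1+B_2$ and
\[
B_1=g_0V'h_v-\frac a2\,g_0V\dv v,\qquad
B_2(z)=-\frac{g_0^2}2V'(z)\int[v(z)-v(y)]\cdot\nabla k_\epsilon(z-y)\,V'(y)\dd^2y .
\]
The observable $B(z)$ is even and local at $(z,\tau)$. It vanishes unless $z$ is within $2\epsilon$ of $\supp\nabla v$. We have to show that the right-hand side of~\eqref{eq:exact} tends to zero.

Since $\|B_2\|_\tau\lesssim\e^{(2a-2)\tau}$, Lemma~\ref{lem:lin}(a) gives $\|(P_{t,\tau}B_2)^\circ\|_t\lesssim\e^{-\theta\tau}\e^{at}$. For $B_1$, a Gaussian computation gives
\[
P_{t,\tau}(V'h_v)(z)=-2\beta\e^{at}\sin\beta\phi(z)\,h_v(z)-\beta^2V_{0,t}(z)\int\rho_\epsilon(y)\,[v(z+y)-v(z)]\cdot\nabla C_{t,\tau}(y)\dd^2y .
\]
The first term has norm $\lesssim\e^{at}\e^{t-\tau}$. In the integral we replace $C_{t,\tau}$ by $C_\tau$ and linearise $v$, with an error $O(\e^{t-\tau})$. What remains is determined by
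\[
\int\rho_\epsilon(y)\,y_\mu\partial_\nu C_\tau(y)\dd^2y=-\pi\delta_{\mu\nu}\int_0^\infty(rC_\tau')'\,rC_\tau'\dd r=-\frac{\delta_{\mu\nu}}{8\pi},
\]
where we used that $rC_\tau'=-1/2\pi$ for $r\ge\epsilon$. The second term is thus $\frac a2V_{0,t}\dv v$ up to the same error, and this cancels the second term of $B_1$. With $\gamma=\theta/2<1$ we conclude that
\[
\|(P_{t,\tau}B)^\circ\|_t\lesssim\e^{-\gamma\tau}\e^{(a+\gamma)t},\qquad a+\gamma<2 .
\]

Lemma~\ref{lem:power}(b) now applies to $B$, regarded as an observable of order zero. Fix a small $\ell$, let $t=\ln(r_0/\ell)$, and put $c_B(z)=c(B^K_t(z))$. By~\eqref{eq:prod},
\[
\big|\ev{(B(z)-c_B(z))\,Y}\big|\lesssim\e^{-\gamma\tau}.
\]
For small $\ell$, the number $c_B(z)$ involves $g$ only where $g=g_0$. It is therefore a fixed linear functional of $v(z+\cdot)$, and this functional annihilates constant vector fields. As $\int v(z+\cdot)\dd^2z$ is constant, $\int c_B(z)\dd^2z=0$. The right-hand side of~\eqref{eq:exact} is thus $O(\epsilon^\gamma)$. Theorem~\ref{thm:conv} and dominated convergence give~\eqref{eq:ward}. \qed

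\subsection{Proof of theorem~\ref{thm:ad} (Adiabatic limit)}\label{sec:ad}

\paragraph{Existence.}
Fix $Y$, let $M=3N+4$, and let $Y_t=\prod_i(A_i)^K_t(x_i)$ with $K\theta\ge M$. For large $j$ we have $g_j=g_0$ on all the balls $B(x_i,p)$, so that $Y_t$ does not depend on $j$. Each factor of $Y_t$ is $O(\e^{3t})$ in every $L^q$. Lemma~\ref{lem:local} therefore gives
\begin{equation}\label{eq:approx}
|\ev{Y}-\ev{Y_t(\phi_t)}|\lesssim\e^{-t}
\end{equation}
for all large $t\le\tau$, uniformly in $\tau$ and $j$.

Fix a large integer $t$ and consider the laws of $\phi_t$ modulo $2\pi/\beta$. By Lemma~\ref{lem:corr}(a) they are tight in $C^1_{\rm loc}$, with uniform moment bounds. They are determined by the numbers $\ev{\cos\phi_t(J)}$ of Lemma~\ref{lem:corr}(b). These numbers converge as $\tau\to\infty$, by Theorem~\ref{thm:conv} with the factor $F=\cos\phi_t(J)$, and the limits are bounded and monotone in $g$. Any $g\in C_c^\infty$ with $0\le g\le g_0$ is dominated by $g_j$ for large $j$. So as $j\to\infty$ the limits converge to their supremum over all such $g$. Hence the laws converge, first as $\tau\to\infty$ and then as $j\to\infty$, to a limit that does not depend on the sequence.

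By Lemma~\ref{lem:power}(c) and Cauchy's estimate, $Y_t$ is polynomially bounded and converges as $\tau\to\infty$ uniformly on compact sets of fields. Thus $\lim_j\lim_\tau\ev{Y_t(\phi_t)}$ exists and is independent of the sequence. By~\eqref{eq:approx} the same is true for $\ev{Y}$.

Euclidean covariance follows from the independence of the sequence. The bound~\eqref{eq:growth} is~\eqref{eq:prod}, in which $K$ does not depend on $N$. The Ward identity passes to the limit by dominated convergence.

\paragraph{Reflection positivity.}
Let $\vartheta$ be the reflection $x^0\to-x^0$. For $J,J'$ as in Lemma~\ref{lem:corr}(b), both supported in $x^0>\epsilon$, the expectation $\E\,\e^{\ii\phi(J')-\ii\phi(\vartheta J)}$ vanishes unless the total charges agree. In that case it equals
\[
\exp\big[-\tfrac12(J,C_\tau*J)-\tfrac12(J',C_\tau*J')+(\vartheta J,C_\infty*J')\big],
\]
because $C_\tau=C_\infty$ at distances larger than $\epsilon$. For neutral $J,J'$ the kernel $(\vartheta J,C_\infty*J')$ is positive semi-definite, since it is obtained by integrating $\e^{-|k|(x^0+y^0)+\ii k(x^1-y^1)}/4\pi|k|$ over $k\in\R$. At a fixed non-zero charge it differs from such a kernel by terms $f(J)+f(J')$ with $f$ real. By the Schur product theorem, $\E$ is reflection positive on periodic functionals of the field in $x^0>\epsilon$. The same then holds for $\ev{\,\cdot\,}$ if the coupling is $g'=g\,1_{|x^0|>\epsilon}$ with $g$ symmetric under $\vartheta$.

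It remains to compare $g'$ with $g\in C_c^\infty$, for points $x_i$ at a fixed distance from the line $x^0=0$. Along the linear interpolation from $g'$ to $g$, the derivative of $\ev{Y}$ is
\[
\int_{|z^0|\le\epsilon}g(z)\big(\ev{V(z)Y}-\ev{V(z)}\ev{Y}\big)\dd^2z .
\]
The bracket is unchanged if we subtract $c(V^K_t(z))$ from $V(z)$. It is then bounded uniformly in $\epsilon$ by~\eqref{eq:prod}. Here we use that Lemma~\ref{lem:power}(a) for $V$ needs only a bound on $|g|$, and that for small $\ell$ the coefficients of the $A_i$ at scales $s\ge t$ do not involve $g$ in the strip. The two couplings thus give expectations that differ by $O(\epsilon)$. Letting $\epsilon\to0$ and then $j\to\infty$ along radial $g_j$ proves reflection positivity for compactly supported test functions. By~\eqref{eq:growth} it extends to Schwartz functions that vanish to infinite order at coinciding points.

\paragraph{Short distances.}
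Let $\ell=|x-y|/3$ be small, and put $\e^t=\ell^{-1-\sigma}$, where $\sigma>0$ is so small that $(2a-\theta)(1+\sigma)<2a$. Lemma~\ref{lem:power}(c) and Lemma~\ref{lem:local} with large $M$ give
\[
\ev{[V](x)[V](y)}=\big\langle V_{0,t}(x)V_{0,t}(y)\big\rangle+o(\ell^{-2a}),
\]
uniformly in $\tau$ and in large $j$. A product of two cosines is a sum of cosines with positive coefficients. By Lemma~\ref{lem:corr}(b), the first term is therefore at least its value at $g=0$, which is $2(\mu|x-y|)^{-2a}$. \qed

\section{Minkowski case}

\subsection{Preliminaries}

We use the reconstruction theorem of Osterwalder and Schrader~\cite{OS1,OS2} in the following form. Let $\mathcal S_0(\R^{2N})$ be the space of Schwartz functions that vanish with all derivatives at coinciding points, and let
\[
|f|_k=\sup_{x,\ |\alpha|\le k}(1+x^2)^{k/2}|\partial^\alpha f(x)| .
\]
Suppose that functionals $S_N$ on $\mathcal S_0(\R^{2N})$, with $S_0=1$ and indexed by the components of finitely many tensor fields, are Euclidean covariant, symmetric and reflection positive. Suppose also that they satisfy the linear growth condition
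\begin{equation}\label{eq:E0}
|S_N(f)|\le C(N!)^C|f|_{kN}
\end{equation}
for some fixed $C$ and $k$. Then the $S_N$ are the Schwinger functions of a unique family of Wightman distributions that are tempered, Poincar\'e covariant, positive and local, and satisfy the spectral condition. At time-ordered points, $S_N$ is the Fourier--Laplace transform of the corresponding Wightman distribution. The Euclidean cluster property is needed only for uniqueness of the vacuum. The theorem is written for four dimensions in~\cite{OS1,OS2}, and holds equally in two.

\subsection{Proof of theorem~\ref{thm:mink} (Stress tensor)}

Let $S_N(f)=\int f\,\ev{A_1(x_1)\cdots A_N(x_N)}_\infty$. Symmetry is evident, and covariance and reflection positivity are part of Theorem~\ref{thm:ad}. For $f\in\mathcal S_0(\R^{2N})$, Taylor's formula around the nearest coinciding configuration gives
\[
|f(x)|\le C^N\ell^{3N}(1+|x|)^{-2N-1}|f|_{3N},
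\]
with $\ell$ as in~\eqref{eq:growth}. Together with~\eqref{eq:growth} this yields $|S_N(f)|\le(CN^C)^N|f|_{3N}$, and hence~\eqref{eq:E0}. The Wightman reconstruction theorem then provides the Hilbert space and the fields.

By~\eqref{eq:ward} with $v$ supported away from the $x_i$, every Schwinger function that contains $\partial^\mu\hat T_{\mu\nu}$ vanishes at distinct points. The Fourier--Laplace transform is injective, so every Wightman distribution that contains $\partial^\mu\hat T_{\mu\nu}$ vanishes as well. Thus $\partial^\mu\hat T_{\mu\nu}=0$ on the Wightman domain.

Finally, the trace of $\hat T_{\mu\nu}$ is $2g_0(1-\beta^2/8\pi)[V]$. If it were a multiple of the identity, the two-point function of $[V]$ would be constant. This contradicts the last assertion of Theorem~\ref{thm:ad}. \qed

\begin{thebibliography}{99}
\small
\bibitem{BK02} H.~Babujian, M.~Karowski, \emph{Sine-Gordon breather form factors and quantum field equations}, arXiv:hep-th/0204097.
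\bibitem{BR} D.~Bahns, K.~Rejzner, \emph{The quantum Sine Gordon model in perturbative AQFT}, Commun. Math. Phys. \textbf{357} (2018) 421.
\bibitem{BW} R.~Bauerschmidt, C.~Webb, \emph{The Coleman correspondence at the free fermion point}, arXiv:2010.07096.
\bibitem{BGN} G.~Benfatto, G.~Gallavotti, F.~Nicol\`o, \emph{On the massive sine-Gordon equation in the first few regions of collapse}, Commun. Math. Phys. \textbf{83} (1982) 387.
\bibitem{Bha} D.~Bhattacharya, \emph{The marginal sine-Gordon field theory}, arXiv:2611.29024.
\bibitem{BRV} B.~Bonnefont, H.~Rajam\"aki, V.~Vargas, \emph{Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model}, arXiv:2610.32927.
\bibitem{BK87} D.~C.~Brydges, T.~Kennedy, \emph{Mayer expansions and the Hamilton--Jacobi equation}, J. Stat. Phys. \textbf{48} (1987) 19.
\bibitem{CHS} A.~Chandra, M.~Hairer, H.~Shen, \emph{The dynamical sine-Gordon model in the full subcritical regime}, arXiv:1808.02594.
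\bibitem{DH} J.~Dimock, T.~R.~Hurd, \emph{Sine-Gordon revisited}, Ann. Henri Poincar\'e \textbf{1} (2000) 499.
\bibitem{FC} M.~B.~Fr\"ob, D.~Cadamuro, \emph{Local operators in the Sine-Gordon model: $\partial_\mu\phi\,\partial_\nu\phi$ and the stress tensor}, arXiv:2205.09223.
\bibitem{F76} J.~Fr\"ohlich, \emph{Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems}, Commun. Math. Phys. \textbf{47} (1976) 233.
\bibitem{FP77} J.~Fr\"ohlich, Y.~M.~Park, \emph{Remarks on exponential interactions and the quantum sine-Gordon equation in two space-time dimensions}, Helv. Phys. Acta \textbf{50} (1977) 315.
\bibitem{FP78} J.~Fr\"ohlich, Y.~M.~Park, \emph{Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems}, Commun. Math. Phys. \textbf{59} (1978) 235.
\bibitem{Gin} J.~Ginibre, \emph{General formulation of Griffiths' inequalities}, Commun. Math. Phys. \textbf{16} (1970) 310.
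\bibitem{GM} M.~Gubinelli, S.-J.~Meyer, \emph{The FBSDE approach to sine-Gordon up to $6\pi$}, arXiv:2401.13648.
\bibitem{GP} M.~Gubinelli, P.~Paulovics, \emph{Composite local observables of sine-Gordon via stochastic analysis}, arXiv:2611.14296.
\bibitem{KVW} A.~Karrila, T.~Virtanen, C.~Webb, \emph{Operator product expansions of derivative fields in the sine-Gordon model}, arXiv:2503.21326.
\bibitem{LRV} H.~Lacoin, R.~Rhodes, V.~Vargas, \emph{A probabilistic approach of ultraviolet renormalisation in the boundary Sine-Gordon model}, arXiv:1903.01394.
\bibitem{Mey} S.-J.~Meyer, \emph{An FBSDE construction of the sine-Gordon EQFT for $\beta^2<\frac67 8\pi$ and perturbative renormalization in the full subcritical regime}, arXiv:2607.20632.
\bibitem{NRS} F.~Nicol\`o, J.~Renn, A.~Steinmann, \emph{On the massive sine-Gordon equation in all regions of collapse}, Commun. Math. Phys. \textbf{105} (1986) 291.
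\bibitem{OS1} K.~Osterwalder, R.~Schrader, \emph{Axioms for Euclidean Green's functions}, Commun. Math. Phys. \textbf{31} (1973) 83.
\bibitem{OS2} K.~Osterwalder, R.~Schrader, \emph{Axioms for Euclidean Green's functions II}, Commun. Math. Phys. \textbf{42} (1975) 281.
\bibitem{Pel} J.~Pelai\v{c}, \emph{The subcritical finite-volume massive sine-Gordon model}, preprint (2025).
\bibitem{Pol} J.~Polchinski, \emph{Renormalization and effective Lagrangians}, Nucl. Phys. B \textbf{231} (1984) 269.
\bibitem{Vih} S.~Vihko, \emph{The massless sine-Gordon model with logarithmic correlations in arbitrary dimension}, arXiv:2606.06657.
\end{thebibliography}

\end{document}
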